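\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\GAP}{\mathrm{GAP}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sep}{sep}
\allowdisplaybreaks

\title{Rounded Eigenvector Inequalities for Sparsest Cut\\ and the $\ell_1$ Distortion of Hypermetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

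\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $\log\log n$, how well the hypermetric inequalities approximate the cut cone.
These inequalities are Chv\'atal--Gomory roundings of eigenvector inequalities, and they include the triangle and pentagonal inequalities.
We construct hypermetric spaces on at most $n$ points that need distortion $\Omega(\sqrt{\log n}/\log\log n)$ to embed into $\ell_1$, even on average. The known upper bound is $O(\sqrt{\log n})$.
Our examples satisfy all gap inequalities of Laurent and Poljak, and they can be made feasible for the Sherali--Adams hierarchy as well.
Consequently, the semidefinite relaxation of uniform Sparsest Cut has integrality gap $\Omega(\sqrt{\log n}/(k+\log\log n))$ after adding all gap inequalities and $k$ Sherali--Adams rounds.
The best previous bound was $\exp(\Omega(\sqrt{\log\log n}))$, even when only the pentagonal inequalities are added.
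The proof extends the observation of Dey, Jiang, Kazachkov, Lodi and Mu\~noz that dense rounded eigenvector inequalities are shallow, and applies it on a point set introduced in a recent preprint of OpenAI.
\end{abstract}

\textbf{Key words.} Hypermetric inequalities, gap inequalities, Sparsest Cut, Sherali--Adams hierarchy

\section{Introduction}

Given capacities $c_{ij}\ge0$ on the pairs of $[n]$, the uniform Sparsest Cut problem is
\begin{equation}\label{SC}\tag{SC}
\min\left\{\frac{\sum_{i<j}c_{ij}\,d(i,j)}{\sum_{i<j}d(i,j)}\ :\ d=d_A,\ \emptyset\ne A\subsetneq[n]\right\},
\end{equation}
where $d_A(i,j)=|\mathbf 1_A(i)-\mathbf 1_A(j)|$.
The functions $d_A$ generate the \emph{cut cone} $\CUT_n$, whose elements are the semimetrics that embed isometrically into $\ell_1$.
One obtains relaxations of \eqref{SC} by letting $d$ range over the solutions of a family of valid inequalities.

Throughout, $d$ is a symmetric matrix with zero diagonal, $J$ is the all-ones matrix, and $Y=J-2d$.
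For a cut we have $Y=ff^\T$ with $f\in\{\pm1\}^n$, so the \emph{eigenvector inequalities} $b^\T Yb\ge0$ are valid.
In terms of $d$, they read $\sum_{i<j}b_ib_jd(i,j)\le(\sum_ib_i)^2/4$.
When $b$ is integral and has odd sum, Chv\'atal--Gomory (CG) rounding of the right-hand side gives
\begin{equation}\label{eq:BH}
b^\T Yb\ge1 .
\end{equation}
Up to a change of variables, these are the Boros--Hammer (BH) inequalities \cite{BH93,DL97}.
The homogeneous ones are the \emph{hypermetric inequalities}
\begin{equation}\label{eq:hyp}
\sum_{i<j}b_ib_j\,d(i,j)\le0\qquad\text{for all }b\in\Z^n\text{ with }\sum_ib_i=1,
\end{equation}
and a metric that satisfies them is called \emph{hypermetric}.
The vectors $(1,1,-1)$ and $(1,1,1,-1,-1)$ give the triangle and pentagonal inequalities.
Taking the best possible right-hand side for each $b$ gives the \emph{gap inequalities} of Laurent and Poljak \cite{LP96}:
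\begin{equation}\label{eq:gap}
b^\T Yb\ge\gamma(b)^2\quad\text{for all }b\in\R^n,\qquad\text{where }\gamma(b)=\min_{f\in\{\pm1\}^n}|b^\T f|.
\end{equation}
They imply $Y\succeq0$, \eqref{eq:BH} and \eqref{eq:hyp}. We write $\GAP_n$ for the set of $d$ that satisfy \eqref{eq:gap}.

A second source of inequalities is the Sherali--Adams hierarchy.
We write $d\in\SA_{n,k}$ if there are probability distributions $p_T$ on $\{\pm1\}^T$, one for each $T\subseteq[n]$ with $|T|\le k$, which have consistent marginals and satisfy $d(i,j)=p_T(f_i\ne f_j)$ for $i,j\in T$.

The Goemans--Linial relaxation of \eqref{SC} asks only that $d$ be of \emph{negative type}, that is, a squared Euclidean distance obeying the triangle inequalities.
Its quality is bounded by the following two results.

\begin{proposition}[\cite{ARV09,CNR24}]\label{prop:upper}
The Goemans--Linial relaxation of \eqref{SC} has integrality gap $O(\sqrt{\log n})$.
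Every $n$-point metric of negative type embeds into $\ell_1$ with distortion $O(\sqrt{\log n})$.
\end{proposition}

The exponent $1/2$ is optimal in both statements \cite{OAI26,NY18}.
How much is gained by imposing the other hypermetric inequalities?
The question goes back to Khot and Vishnoi \cite{KV15}, who left open whether their example satisfies some or all of them; see also \cite{HMM07}.
To our knowledge, it has not been ruled out that the pentagonal inequalities alone lower both bounds to $(\log n)^{o(1)}$.

\subsection{Contributions}

We show that the exponent stays at $1/2$. Let $\avg(d)=n^{-2}\sum_{i,j}d(i,j)$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all integers $n\ge16$ and $k\ge2$, some $d\in\GAP_n\cap\SA_{n,k}$ has $\avg(d)\ge c$ and
\[
\avg(d')\le C\,\frac{k+\log\log n}{\sqrt{\log n}}\qquad\text{for every }d'\in\CUT_n\text{ with }d'\le d\text{ entrywise.}
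\]
\end{theorem}

\begin{corollary}\label{cor:main}
There are absolute constants $c,C>0$ such that the following hold for $n\ge16$ and $k\ge2$.
\begin{enumerate}
\item[(i)] The largest $\ell_1$ distortion of a hypermetric space with at most $n$ points lies between $c\sqrt{\log n}/\log\log n$ and $C\sqrt{\log n}$.
\item[(ii)] The relaxation of \eqref{SC} over the nonzero points of $\GAP_n\cap\SA_{n,k}$ has integrality gap between $c\sqrt{\log n}/(k+\log\log n)$ and $C\sqrt{\log n}$.
\end{enumerate}
\end{corollary}

Our starting point is an observation of Dey, Jiang, Kazachkov, Lodi and Mu\~noz \cite[Section~3.4]{DJKLM26}.
Rounding moves the constant term of an eigenvector inequality by a bounded amount, whatever the vector $b$.
Hence a dense rounded inequality cuts only slightly into the semidefinite relaxation.
In our notation, if $Y\succeq0$, then $(1-\varepsilon)Y+\varepsilon I$ satisfies \eqref{eq:BH} for every $b$ with at least $1/\varepsilon$ nonzero entries.

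This repair adds about $\varepsilon/2$ to every short distance, which our examples cannot afford.
We therefore measure density differently, by the cost $W(b)$ of transporting $b$ to a single point, and we replace $I$ by a matrix built from random partitions at all scales.
This matrix gives slack proportional to $W(b)$, so the observation of \cite{DJKLM26} disposes of every $b$ with $W(b)$ large.
The other vectors can still have large support.
However, the functions that they define have small Rademacher complexity, and this lets us verify all their inequalities by one sampling argument.

\section{Related literature}

Deza and Laurent \cite{DL97} give a full account of the hypermetric cone, including the fact that hypermetrics are of negative type.
The link between the BH inequalities and rounded semidefinite inequalities is discussed in \cite{LS12}, and \cite{DJKLM26} places them in a wider family of CG roundings.
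Avis and Umemoto \cite{AU03} studied these inequalities in relaxations of Max-Cut.

Khot and Vishnoi \cite{KV15} found the first negative type metrics with unbounded $\ell_1$ distortion.
The approach through the Heisenberg group \cite{LN06,CKN09} culminated in the bound $\Omega(\sqrt{\log n})$ of Naor and Young \cite{NY18}.
For the uniform problem, the integrality gap was shown to be $\Omega(\log\log n)$ in \cite{DKSV06} and $\exp(\Omega(\sqrt{\log\log n}))$ in \cite{KM13}.
A recent preprint of OpenAI \cite{OAI26} proves $\Omega(\sqrt{\log n}/(\log\log n)^3)$ along a sequence of sizes.
The results of \cite{NY18,OAI26} concern the basic relaxation, with triangle inequalities only.

Much less is known for stronger relaxations.
Khot and Saket \cite{KS09} and Raghavendra and Steurer \cite{RS09} obtained unbounded gaps for the semidefinite relaxation combined with Sherali--Adams rounds.
The best bound we know of is $\exp(\Omega(\sqrt{\log\log n}))/k$ for $k$ rounds, due to Kane and Meka \cite[Theorem~1.5]{KM13}.
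These results cover hypermetric inequalities of small support.
Corollary~\ref{cor:main} improves both the gap and the number of Sherali--Adams rounds, and it places no limit on the support.
For the hierarchy without the semidefinite constraint, see \cite{CMM09}.

We borrow substantially from \cite{OAI26}.
The point set of Section~\ref{sec:charts} is taken from there, with other parameters.
So is the device of pairing a very small and a very large Hilbert component, which appears in \eqref{eq:Psi}.
The bound on $\ell_1$ semimetrics in Section~\ref{sec:cuts} and the passage to uniform demands also follow that paper; we include the proofs because our parameters differ.
That paper repairs the triangle inequalities with a multiscale kernel, and in \cite{RS09,CMM09} small local errors are absorbed by added noise.
What is new here is the square-wave kernel of Section~\ref{sec:kernel} and the proof, in Section~\ref{sec:feasible}, that the resulting semimetric lies in $\GAP_n\cap\SA_{n,k}$.

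\section{A semimetric on rounded projections}

\subsection{Parameters, directions and charts}\label{sec:charts}

Fix $k\ge2$, a large integer constant $L$, and a dimension $m$. Set
\[
M=2^km,\qquad\delta=M^{-3},\qquad\kappa=M^{-5},\qquad\eta=M^{-L},\qquad\tau=\eta^3,\qquad N=\eta^{-9}.
\]
The letters $c,C$ denote positive absolute constants, which until Section~\ref{sec:final} do not depend on $L$.
We write $O^*(a)$ for a quantity of absolute value at most $M^Ca$.
Only finitely many such estimates occur, so we can fix $L$ large enough that each term $O^*(\eta^{1/2})$ below is at most $M^{-10}$.
We then assume $m\ge m_0(L)$. In particular, $CL\log M\le M$.
Euclidean norms in $\R^m$ are written $|\cdot|$.

Let $\sigma:\R\to\{\pm1\}$ have period $1$, with $\sigma=1$ on $[0,\frac12)$ and $\sigma=-1$ on $[\frac12,1)$.

\begin{definition}
A \emph{basic function} on the unit sphere of $\R^m$ is a function
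\[
g\longmapsto g^{(j)}\prod_{l=1}^q\sigma(\ip g{z_l}+a_l),\qquad 0\le j\le m,\quad 0\le q\le k,\quad |z_l|\le m,\quad a_l\in\R,
\]
where $g^{(j)}$ is the $j$th coordinate of $g$ and $g^{(0)}=1$.
A \emph{mixture of mass $A$} is an integral of basic functions against a signed measure of total variation at most $A$.
\end{definition}

We will choose unit vectors $g_{s,i}\in\R^m$ for $s\in[m]$ and $i\in[N]$.
Let $\E_s$ denote the average over $g\in\{g_{s,1},\dots,g_{s,N}\}$, and let $\E_0$ denote the average over the whole sphere.

\begin{lemma}\label{lem:directions}
The vectors $g_{s,i}$ can be chosen with the following properties.
\begin{enumerate}
\item[(i)] For each $s$, they are pairwise nonparallel and $\E_s\,gg^\T\succeq I/(2m)$.
\item[(ii)] For each unit vector $e$, at least $m/2$ indices $s$ satisfy $\max_i|\ip{g_{s,i}}e|\le\lambda:=8\sqrt{(\log N)/m}$.
\item[(iii)] For each $s$, each mixture $\varphi$ of mass $1/\eta$, and each $1$-Lipschitz $h:\R\to\R$, we have $|\E_0h(\varphi)-\E_sh(\varphi)|\le2\eta$.
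\end{enumerate}
\end{lemma}

\begin{proof}
Take independent uniform vectors. We show that each property fails with probability less than $1/3$.

(i) The vectors are almost surely nonparallel.
The expected squared Frobenius norm of $\E_sgg^\T-I/m$ is at most $1/N$.
By Markov's inequality and a union bound, the failure probability is at most $4m^3/N$.

(ii) Consider the seminorm $\Xi(e)=(\sum_s\max_i\ip{g_{s,i}}e^2)^{1/2}$.
For a unit vector $e$, the even moments of $\sqrt m\ip ge$ are at most those of a standard Gaussian, so $\E_0\exp(m\ip ge^2/4)\le\sqrt2$.
Thus $\exp(m\,\Xi(e)^2/4)$ has expectation at most $(\sqrt2N)^m$, and $\Xi(e)^2>8\log N$ has probability at most $(\sqrt2/N)^m$.
The sphere has a $\frac12$-net of size $5^m$, and the maximum of $\Xi$ on the sphere is at most twice its maximum on the net.
Hence, except with probability $(5\sqrt2/N)^m$, we have $\Xi^2\le32\log N$ on the sphere. This implies (ii).

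(iii) An arrangement of $H$ hyperplanes in $\R^p$ has at most $(2H+1)^p$ faces.
For $|z|\le m$ and $a\in[0,1)$, the vector $(\sigma(\ip{g_{s,i}}z+a))_{i\in[N]}$ is determined by the face containing $(z,a)$ in an arrangement of at most $5mN$ hyperplanes in $\R^{m+1}$.
So the basic functions have at most $(m+1)(k+1)(11mN)^{k(m+1)}=\exp(O^*(1))$ restrictions to the sample.
They are bounded by $1$, so the maximal inequality for finite classes bounds their Rademacher average by $O^*(N^{-1/2})$.

Let $D_s$ be the supremum of $\big|\E_0|\varphi|-\E_s|\varphi|\big|$ over mixtures of mass $2/\eta$.
Passing to these mixtures multiplies the Rademacher average by at most $2/\eta$.
By the symmetrization and contraction inequalities \cite[Chapter~11]{BLM13}, the expectation of $D_s$ is at most four times the resulting average, hence $O^*(\eta^{7/2})$.
Except with probability $O^*(\eta^{1/2})$, we therefore have $D_s\le\eta^3/3$ for all $s$.

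Now let $h$ and $\varphi$ be as in (iii), so that $|\varphi|\le1/\eta$.
On $[-1/\eta,1/\eta]$, the linear interpolant of $h$ at the multiples of $\eta$ is within $\eta/2$ of $h$.
It equals a constant plus $\sum_a\alpha_a|\cdot-a|$, where $a$ runs over the at most $3\eta^{-2}$ nodes and $|\alpha_a|\le1$.
Each $\varphi-a$ is a mixture of mass $2/\eta$.
So the error in (iii) is at most $\eta+3\eta^{-2}D_s\le2\eta$.
\end{proof}

Fix such vectors. Taking $h$ to be the identity and rescaling, we get
\begin{equation}\label{eq:sampling}
|\E_0\varphi-\E_s\varphi|\le\eta A\qquad\text{for every mixture $\varphi$ of mass $A$.}
\end{equation}

For $x\in[-2,2]^m$ and $s\in[m]$, define the label
\[
v_s(x)=\Big(s,\big(\tau\lfloor\ip{g_{s,i}}x/\tau\rfloor\big)_{i\in[N]}\Big).
\]
The $s$th \emph{chart} $V_s$ is the range of $v_s$, and $V=V_1\cup\dots\cup V_m$.
We write a point of $V$ as $v=(s(v),\xi(v))$.
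Counting faces as above gives
\begin{equation}\label{eq:size}
\log|V|\le CLm\log M .
\end{equation}
For $v,w$ in the same chart, let
\[
\ell(v,w)=\frac1N\sum_i|\xi_i(v)-\xi_i(w)|,\qquad\rho(v,w)=\min\{1,\ell(v,w)\}.
\]
For points of different charts, let $\rho(v,w)=1$. Then $\rho$ is a metric on $V$, and $\ell\le m\rho$ within each chart.

The \emph{position} of $v\in V_s$ is the least-squares point $x_v=(\E_sgg^\T)^{-1}\frac1N\sum_i\xi_i(v)g_{s,i}$.
Lemma~\ref{lem:directions}(i) gives $|x_{v_s(x)}-x|\le2m\tau$ and, within a chart, $|x_v-x_w|\le2m\,\ell(v,w)$.
Hence, for all $v\in V_s$ and $w\in V$,
\begin{equation}\label{eq:position}
|x_v|\le3\sqrt m,\qquad|\xi_i(v)-\ip{g_{s,i}}{x_v}|\le3m\tau,\qquad|x_v-x_w|\le2m\,\rho(v,w).
\end{equation}

For $F:V\to\R$, let $\|F\|_\BL$ be the larger of $\max|F|$ and the Lipschitz constant of $F$ with respect to $\rho$.
The dual norm on $\R^V$ is
\[
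\|b\|_*=\max\Big\{\sum_vb_vF(v):\|F\|_\BL\le1\Big\}.
\]
Let $b_s$ agree with $b$ on $V_s$ and vanish elsewhere.
Since different charts are at distance $1$, we have $\|b_s\|_*\le\|b\|_*$.
For the same reason, a bound on $\|F\|_\BL$ can be checked on each chart separately, at the cost of a factor $2$.
For a matrix $A$ indexed by $V$, we write $A(b,b')=b^\T Ab'$ and $A(b,u)=b^\T Ae_u$, where $e_u$ is a standard basis vector.

\subsection{A positive semidefinite kernel}\label{sec:kernel}

Let $\theta,\theta'$ be independent with density $a\mapsto\max\{0,\delta-|a|\}/\delta^2$. Define
\[
\psi(a)=\E\,\sigma(a+\theta),\qquad
\Lambda(a)=\int_0^1\sigma(a+t)\sigma(t)\,dt=1-4\dist(a,\Z),
\]
\[
\Lambda_\delta(a)=\int_0^1\psi(a+t)\psi(t)\,dt=\E\,\Lambda(a+\theta-\theta').
\]
We have $\Lambda'=-4\sigma$ almost everywhere.
The derivative $\psi'$ is an integral of translates of $\sigma$ against a signed measure of total variation $2/\delta$.
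It follows that $|\psi'|\le2/\delta$, $|\Lambda_\delta'|\le4$, $|\Lambda_\delta''|\le8/\delta$ and $|\Lambda_\delta-\Lambda|\le8\delta$.

To each $v\in V$ we attach four functions:
\begin{align*}
U_v(g,t)&=\psi(\ip g{x_v}+t),\\
P_v(s,i,t)&=\psi(\ip{g_{s,i}}{x_v}+t),\\
r_v(s,i,t)&=\mathbf 1_{\{s=s(v)\}}\big(\psi(\xi_i(v)+t)-P_v(s,i,t)\big),\\
Z_v(s,i,t,\theta)&=\mathbf 1_{\{s=s(v)\}}\big(\sigma(\xi_i(v)+t+\theta)-\psi(\xi_i(v)+t)\big).
\end{align*}
We regard them as vectors in $L_2$ spaces.
The variables $g$, $i\in[N]$ and $t\in[0,1]$ carry uniform probability measures, $\theta$ carries its own law, and $s\in[m]$ carries counting measure.
By \eqref{eq:position}, $\|r_v\|_\infty=O^*(\eta^3)$. Therefore
\[
o_v=\big(\eta^2-(\eta^{-2}-1)\|r_v\|^2\big)^{1/2}
\]
is well defined and lies in $[\eta/2,\eta]$. Let $G$ be the Gram matrix of the vectors
\begin{equation}\label{eq:Psi}
U_v\oplus Z_v\oplus(\eta P_v+\eta^{-1}r_v)\oplus o_v .
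\end{equation}
Expanding the third component gives $G=K+R$, where
\begin{align*}
K(v,w)&=\ip{U_v}{U_w}+\ip{Z_v}{Z_w}+\ip{P_v+r_v}{P_w+r_w}-\ip{P_v}{P_w},\\
R(v,w)&=\eta^2\ip{P_v}{P_w}+(\eta^{-2}-1)\ip{r_v}{r_w}+o_vo_w.
\end{align*}

We now make $K$ explicit. Put $\Phi_s(z)=\E_s\Lambda_\delta(\ip gz)$ for $0\le s\le m$. For $v\in V_s$, put
\[
K^0(v,w)=\begin{cases}
\frac1N\sum_i\Lambda(\xi_i(v)-\xi_i(w))&\text{if }w\in V_s,\\[3pt]
\frac1N\sum_i\Lambda_\delta(\xi_i(v)-\ip{g_{s,i}}{x_w})&\text{if }w\notin V_s.
\end{cases}
\]
Within a chart, $\ip{Z_v}{Z_w}=\frac1N\sum_i(\Lambda-\Lambda_\delta)(\xi_i(v)-\xi_i(w))$.
Across charts, $\ip{Z_v}{Z_w}=\ip{r_v}{r_w}=0$.
So for $v\in V_s$, $w\in V_{s'}$ and $z=x_v-x_w$,
\begin{equation}\label{eq:K}
K(v,w)=K^0(v,w)+\big(\Phi_0(z)-\Phi_s(z)\big)+\mathbf 1_{\{s\ne s'\}}\big(K^0(w,v)-\Phi_{s'}(z)\big).
\end{equation}
In particular, $K(v,v)=1$. The next lemma says that $K^0$ is the main term of $G$.

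\begin{lemma}\label{lem:kernel}
For all $w\in V$, $\beta\in\R^V$ and $s\ne s'$, the following hold.
\begin{enumerate}
\item[(i)] $R$ is positive semidefinite, it has constant diagonal $\zeta=O^*(\eta)$, and $\|R(\cdot,w)\|_\BL=O^*(\eta)$.
\item[(ii)] $\|K^0(\cdot,w)\|_\BL=O^*(1)$ and $\|K(\cdot,w)-K^0(\cdot,w)\|_\BL=O^*(\eta)$.
\item[(iii)] Both $(K-K^0)(\beta_s,\beta_s)$ and $K(\beta_s,\beta_{s'})$ are $O^*(\|\beta\|_*^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The matrix $R$ is a sum of Gram matrices. Its diagonal entries equal $\zeta=\eta^2(1+m\Lambda_\delta(0))$, so $|R|\le\zeta$.
Let $v,v'$ lie in one chart.
The first term of $R$ is $\eta^2\sum_{s\ge1}\Phi_s(x_v-x_w)$, which changes by $O^*(\eta^2\rho(v,v'))$ when $v$ is replaced by $v'$.
Next,
\[
\|r_v-r_{v'}\|_{L_1}\le\tfrac2\delta\big(\ell(v,v')+|x_v-x_{v'}|\big)=O^*(\rho(v,v')).
\]
With the sup-norm bound on $r$, this shows that $\eta^{-2}\ip{r_v}{r_w}$ and $\eta^{-2}\|r_v\|^2$ change by $O^*(\eta\rho(v,v'))$.
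Finally, $|o_v-o_{v'}|\,o_w\le|o_v^2-o_{v'}^2|=O^*(\eta\rho(v,v'))$.

(ii) The first bound holds because $\Lambda$ and $\Lambda_\delta$ are $4$-Lipschitz and bounded by $1$.
For the second, let $|z|,|z'|\le m$.
Integrating $\Lambda'=-4\sigma$ along the segment from $z'$ to $z$ shows that $\Lambda(\ip gz)-\Lambda(\ip g{z'})$ is a mixture of mass $4\sqrt m|z-z'|$.
The same holds for $\Lambda_\delta$. By \eqref{eq:sampling},
\begin{equation}\label{eq:lip}
z\mapsto(\E_0-\E_s)\Lambda(\ip gz)\quad\text{and}\quad z\mapsto\Phi_0(z)-\Phi_s(z)\quad\text{are $O^*(\eta)$-Lipschitz on }|z|\le m.
\end{equation}
Both functions vanish at $0$. This handles the second term of \eqref{eq:K}.
For $w\in V_{s'}$, the third term is
\[
\frac1N\sum_i\Big(\Lambda_\delta\big(\xi_i(w)-\ip{g_{s',i}}{x_v}\big)-\Lambda_\delta\big(\ip{g_{s',i}}{x_w}-\ip{g_{s',i}}{x_v}\big)\Big).
\]
By \eqref{eq:position}, its value and its gradient in $x_v$ are $O^*(\tau)$.

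(iii) Let $A$ be either of the two blocks in question.
By \eqref{eq:K}, it is a signed sum of at most five averages of terms $\Lambda_\delta(\alpha(v)-\alpha'(w))$.
Here each of $\alpha,\alpha'$ is a projection $u\mapsto\ip g{x_u}$ or a label coordinate $\xi_i$, and at least one is a projection.
The mixed second difference of such a term is at most $\frac8\delta|\alpha(v)-\alpha(v')|\,|\alpha'(w)-\alpha'(w')|$.
A projection is $2m$-Lipschitz for every $g$, and the average increment of the label coordinates is $\ell\le m\rho$. Hence
\[
A(v,w)-A(v',w)-A(v,w')+A(v',w')=O^*\big(\rho(v,v')\rho(w,w')\big).
\]
Also $A$ is $O^*(1)$ and is $O^*(1)$-Lipschitz in each variable.
So $w\mapsto A(\beta_s,w)$ has $\BL$ norm $O^*(\|\beta\|_*)$ on the relevant chart, and the claim follows.
\end{proof}

\subsection{Random partitions and the semimetric}

We use the theorem of Fakcharoenphol, Rao and Talwar in the following form.

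\begin{proposition}[\cite{FRT04}]\label{prop:FRT}
Let $(V,\rho)$ be a finite metric space of diameter at most $1$.
There is a random sequence of partitions $\mathcal P_0=\{V\},\mathcal P_1,\dots$, each refining the previous one, such that all cells of $\mathcal P_j$ have diameter at most $2^{-j}$ and
\[
\sum_{j\ge0}2^{-j}\Pr[\mathcal P_j\text{ separates }v\text{ and }w]\le C\log|V|\cdot\rho(v,w)\qquad\text{for all }v,w\in V.
\]
\end{proposition}

Let $\pi$ be the law of the following random vector $f\in\{\pm1\}^V$.
Draw the partitions, choose $j\ge0$ with probability $2^{-j-1}$, and give the cells of $\mathcal P_j$ independent uniform signs.
Let $\Pi=\E_\pi ff^\T$.
By \eqref{eq:size}, $0\le1-\Pi(v,w)\le\min\{1,M^2\rho(v,w)\}$.
Our point is
\begin{equation}\label{eq:Y}
Y=\frac12G+\kappa\Pi+\Big(\frac{1-\zeta}2-\kappa\Big)J,\qquad d=\frac{J-Y}2 .
\end{equation}
The matrix $Y$ is positive semidefinite with unit diagonal, and the coefficient of $J$ is at least $1/3$.

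\begin{lemma}\label{lem:distances}
If $v,w$ lie in one chart, then $d(v,w)\le2\ell(v,w)$. For all $s,s'$ and all $x,y\in[-2,2]^m$,
\[
\big|d(v_s(x),v_{s'}(y))-\E_0\dist(\ip g{x-y},\Z)\big|\le5\delta .
\]
In particular, $d(v_s(x),v_{s'}(y))\le|x-y|/\sqrt m+5\delta$.
\end{lemma}

\begin{proof}
Entrywise, $d=\frac14(1-K)+\frac14(\zeta-R)+\frac\kappa2(1-\Pi)$.
Within a chart, $\frac14(1-K^0)\le\ell$.
The matrices $K-K^0$ and $\zeta J-R$ vanish on the diagonal, so their entries are $O^*(\eta\rho)$ by Lemma~\ref{lem:kernel}.
The last term of $d$ is at most $\delta\rho$. This gives the first claim.

For the second, \eqref{eq:position} and \eqref{eq:K} give $|K(v,w)-\Phi_0(x_v-x_w)|\le8\delta+O^*(\tau)$.
Thus $K(v_s(x),v_{s'}(y))$ is within $16\delta+O^*(\tau)$ of $\E_0\Lambda(\ip g{x-y})$.
The other two terms of $d$ add up to at most $\zeta+\kappa$.
The last claim uses $\E_0|\ip gz|\le|z|/\sqrt m$.
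\end{proof}

\section{Feasibility for the strengthened relaxation}\label{sec:feasible}

We first treat the gap inequalities.
If $\gamma(b)=0$, then \eqref{eq:gap} follows from $Y\succeq0$.
Otherwise we may scale $b$ so that $\gamma(b)=1$ and $b(V)\ge1$, where $b(A)=\sum_{v\in A}b_v$.
If $b(V)\ge2$, then the last term of \eqref{eq:Y} already gives $Y(b,b)\ge4/3$.
This leaves the following vectors.

\begin{definition}
A vector $b\in\R^V$ is \emph{normalized} if $\gamma(b)=1$ and $1\le b(V)<2$. Its \emph{spread} is
\[
W(b)=\min_{u\in V}\|b-e_u\|_* .
\]
\end{definition}

For a normalized $b$ we have $J(b,b)\ge1$, and so
\begin{equation}\label{eq:goal}
Y(b,b)-1\ \ge\ \tfrac12\big(G(b,b)-1-\zeta\big)+\kappa\big(\Pi(b,b)-1\big).
\end{equation}

\subsection{Large spread: rounding gains too little}

\begin{lemma}\label{lem:spread}
Every normalized $b$ satisfies $\Pi(b,b)\ge1+W(b)/6$.
\end{lemma}

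\begin{proof}
Fix an outcome of the partitions, and put $Q_j=\sum_{A\in\mathcal P_j}b(A)^2$.
Since $\Pi(b,b)$ is the expectation of $\sum_j2^{-j-1}Q_j$, it is enough to prove $W(b)\le6\sum_j2^{-j-1}(Q_j-1)$.

Call a cell $A$ \emph{light} if $|b(A)|<1$, and \emph{heavy} otherwise.
Every signed sum $\sum_{A\in\mathcal P_j}\pm b(A)$ has absolute value at least $1$.
Flipping a light cell changes such a sum by less than $2$, and therefore cannot change its sign.
Let $a$ be the total of $|b(A)|$ over the light cells of $\mathcal P_j$.
It follows that every signed sum over the heavy cells alone has absolute value at least $1+a$.
Averaging its square over all signs gives $Q_j\ge(1+a)^2\ge1+2a$. Hence
\begin{equation}\label{eq:l1l2}
\sum_{A\in\mathcal P_j}|b(A)|-1\le Q_j+a-1\le\tfrac32(Q_j-1).
\end{equation}

Next, every $A\in\mathcal P_j$ with $b(A)\ge1$ contains some $A'\in\mathcal P_{j+1}$ with $b(A')\ge1$.
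Otherwise all subcells of $A$ of positive mass are light.
Flipping them one at a time would take the signed sum from $b(V)>0$ to at most $b(V)-2<0$, which is impossible.
The cells are eventually singletons, so there is a point $u$ whose cell has mass at least $1$ at every level.
For $\beta=b-e_u$, the left-hand side of \eqref{eq:l1l2} then equals $\sum_{A\in\mathcal P_j}|\beta(A)|$.

Let $\|F\|_\BL\le1$, and choose a representative in every cell.
Write $F(v)$ as a telescoping sum along the representatives of the cells containing $v$.
The step from level $j-1$ to level $j$ depends only on the cell of $v$ in $\mathcal P_j$, and it has absolute value at most $2^{-j+1}$. Thus
\[
\sum_v\beta_vF(v)\le\sum_{j\ge0}2^{-j+1}\sum_{A\in\mathcal P_j}|\beta(A)|\le6\sum_{j\ge0}2^{-j-1}(Q_j-1).\qedhere
\]
\end{proof}

By \eqref{eq:goal} and Lemma~\ref{lem:spread}, it remains to show that every normalized $b$ satisfies
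\begin{equation}\label{eq:target}
G(b,b)\ge1+\zeta-\kappa W(b)/3 .
\end{equation}
If $W(b)\ge6/\kappa$, the right-hand side is negative, and the unrounded inequality $G(b,b)\ge0$ suffices.
This is the argument of \cite{DJKLM26}, with spread in place of support size.

\subsection{Small spread: comparison with a random cut}

\begin{lemma}\label{lem:small}
If $b$ is normalized and $W=W(b)$, then $G(b,b)\ge1+\zeta-O^*(\eta W+W^2)$.
\end{lemma}

\begin{proof}
Write $b=e_u+\beta$ with $\|\beta\|_*=W$.
By Lemma~\ref{lem:kernel}(i),
\[
R(b,b)\ge\zeta+2R(\beta,u)\ge\zeta-O^*(\eta W).
\]
By parts (ii) and (iii) of the same lemma,
\begin{equation}\label{eq:expand}
K(b,b)=1+\sum_s\big(2K^0(\beta_s,u)+K^0(\beta_s,\beta_s)\big)+O^*(\eta W+W^2).
\end{equation}

We define a random $f\in\{\pm1\}^V$, independently on each chart.
For the chart $V_s$, draw $i,t,\theta,\theta'$ and set
\[
f_v=\sigma(a+t)\,\sigma(\xi_i(v)+t)\quad(v\in V_s),\qquad
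a=\begin{cases}\xi_i(u)&\text{if }u\in V_s,\\ \ip{g_{s,i}}{x_u}+\theta-\theta'&\text{if }u\notin V_s.\end{cases}
\]
Then $f_u=1$, and for $v,w\in V_s$ we have $\E f_v=K^0(v,u)$ and $\E f_vf_w=K^0(v,w)$.
Since $\gamma(b)=1$,
\[
1\le\E(b^\T f)^2=1+\sum_s\big(2K^0(\beta_s,u)+K^0(\beta_s,\beta_s)\big)+\sum_{s\ne s'}K^0(\beta_s,u)K^0(\beta_{s'},u).
\]
The last sum is $O^*(W^2)$ by Lemma~\ref{lem:kernel}(ii).
Comparing with \eqref{eq:expand} gives $K(b,b)\ge1-O^*(\eta W+W^2)$.
\end{proof}

\subsection{Intermediate spread: rounding chart by chart}

Suppose that a random variable with mean $a\in(\alpha,\alpha')$ takes no value in $(\alpha,\alpha')$.
Then its variance is at least $(a-\alpha)(\alpha'-a)$. For consecutive integers $\alpha,\alpha'$, this is the computation behind the BH inequalities.
We show that the component $Z$ in \eqref{eq:Psi} supplies the variance that rounding requires in each chart.

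\begin{lemma}\label{lem:middle}
If $b$ is normalized and $W(b)\le6/\kappa$, then $G(b,b)\ge1-O^*(\eta)$.
\end{lemma}

\begin{proof}
Write $U(b)=\sum_vb_vU_v$, and similarly for $P$, $r$ and $Z$. We split the proof into three parts.

\smallskip\noindent\textbf{Part 1.} For $s\in[m]$ and $a\in\R$, define
\[
h_s(a)=\inf_B\big\{\Var B+2|a-\E B|\big\},
\]
where $B$ ranges over the random variables with values in $\{b_s^\T f:f\in\{\pm1\}^V\}$.
Each $h_s$ is $2$-Lipschitz. We claim that
\begin{equation}\label{eq:round}
\Big(\sum_sa_s\Big)^2+\sum_sh_s(a_s)\ge1\qquad\text{for all }a_1,\dots,a_m\in\R .
\end{equation}
Take independent admissible variables $B_1,\dots,B_m$.
Their sum always has the form $b^\T f$, so its square is at least $1$.
Therefore $\sum_s\Var B_s\ge\chi(\sum_s\E B_s)$, where $\chi(a)=\max\{0,1-a^2\}$.
Since $\chi$ is $2$-Lipschitz, we get $\sum_s(\Var B_s+2|a_s-\E B_s|)\ge\chi(\sum_sa_s)$. This proves \eqref{eq:round}.

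\smallskip\noindent\textbf{Part 2.} For each $s$ and $t$, we claim that
\[
\varphi_{s,t}(g)=\sum_{v\in V_s}b_v\,\psi(\ip g{x_v}+t)
\]
is a mixture of mass $O^*(1)$.
The unit ball of $\|\cdot\|_*$ is the convex hull of the vectors $\pm e_v$ and $(e_v-e_w)/\rho(v,w)$.
As $\|b_s\|_*\le1+W(b)=O^*(1)$, it suffices to consider these vectors.
The function $\psi(\ip g{x_v}+t)$ is a mixture of mass $1$. The difference
\[
\psi(\ip g{x_v}+t)-\psi(\ip g{x_w}+t)=\int_0^1\ip g{x_v-x_w}\,\psi'\big(\ip g{px_v+(1-p)x_w}+t\big)\,dp
\]
is a mixture of mass $\frac2\delta\sqrt m|x_v-x_w|=O^*(\rho(v,w))$. The claim follows.

In particular, Lemma~\ref{lem:directions}(iii) applies and gives
\begin{equation}\label{eq:transfer}
\E_sh_s(\varphi_{s,t})\ge\E_0h_s(\varphi_{s,t})-4\eta .
\end{equation}
The claim also gives $\|P(b)\|=O^*(1)$, because $P(b)(s,i,t)=\sum_{s'}\varphi_{s',t}(g_{s,i})$.

\smallskip\noindent\textbf{Part 3.} We may assume $G(b,b)\le1$.
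Then $\|\eta P(b)+\eta^{-1}r(b)\|\le1$ by \eqref{eq:Psi}, and so $\|r(b)\|=O^*(\eta)$.
For fixed $s,i,t$ and random $\theta$, consider
\[
B=\sum_{v\in V_s}b_v\,\sigma(\xi_i(v)+t+\theta).
\]
This variable is admissible for $h_s$.
Its mean is $\varphi_{s,t}(g_{s,i})+r(b)(s,i,t)$, and $B-\E B=Z(b)(s,i,t,\theta)$.
Thus $\E_\theta Z(b)^2\ge h_s(\varphi_{s,t}(g_{s,i}))-2|r(b)(s,i,t)|$.
Average over $i$ and $t$, sum over $s$, and apply \eqref{eq:transfer}. This yields
\[
\|Z(b)\|^2\ge\int_0^1\E_0\sum_sh_s(\varphi_{s,t})\,dt-O^*(\eta).
\]
On the other hand, $\|U(b)\|^2=\int_0^1\E_0(\sum_s\varphi_{s,t})^2\,dt$.
Adding the two and using \eqref{eq:round}, we obtain $G(b,b)\ge\|U(b)\|^2+\|Z(b)\|^2\ge1-O^*(\eta)$.
\end{proof}

\begin{proposition}\label{prop:gap}
The matrix $d$ in \eqref{eq:Y} satisfies every gap inequality.
\end{proposition}

\begin{proof}
We have seen \eqref{eq:target} for $W=W(b)\ge6/\kappa$.
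If $W\le\eta^{1/2}$, apply Lemma~\ref{lem:small}.
If $\eta^{1/2}\le W\le6/\kappa$, apply Lemma~\ref{lem:middle} and recall that $\zeta=O^*(\eta)$.
In both cases, $G(b,b)\ge1+\zeta-O^*(\eta^{1/2})W$, which implies \eqref{eq:target} by the choice of $L$.
\end{proof}

\subsection{Sherali--Adams constraints}

For a signed measure $\nu$ on $\{\pm1\}^V$ and $S\subseteq V$, let $\hat\nu(S)=\int\prod_{v\in S}f_v\,d\nu$.
For a set function $H$, a set $T\subseteq V$ and $f\in\{\pm1\}^T$, let
\[
[H]_f=2^{-|T|}\sum_{S\subseteq T}H(S)\prod_{v\in S}f_v .
\]
Then $[\hat\nu]_f$ is the $\nu$-measure of the set of extensions of $f$.

\begin{proposition}\label{prop:SA}
The matrix $d$ in \eqref{eq:Y} belongs to $\SA_{|V|,k}$.
\end{proposition}

\begin{proof}
We will define a set function $y$ with $y(\emptyset)=1$ and $y(\{v,w\})=Y(v,w)$.
The numbers $p_T(f)=[y]_f$ then sum to $1$, have consistent marginals, and reproduce $d$.
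What has to be proved is that they are nonnegative for $|T|\le k$.

\smallskip\noindent\textbf{Part 1.}
Let $t$ be uniform on $[0,1]$, and let $\theta_1,\dots,\theta_m$ be independent copies of $\theta$.
Consider the random signs $\sigma(a_v+\theta_{s(v)}+t)$, $v\in V$, for three choices of $a$:
\begin{itemize}
\item $a_v=\ip g{x_v}$ with $g$ uniform on the sphere; call the law $\mu_0$;
\item $a_v=\ip g{x_v}$ with $g=g_{s,i}$ and $i$ uniform; call the law $\mu_s$;
\item as for $\mu_s$, except that $a_v=\xi_i(v)$ for $v\in V_s$; call the law $\mu_s'$.
\end{itemize}
Put $\mu=\mu_0+\sum_{s=1}^m(\mu_s'-\mu_s)$, a signed measure of total mass $1$.
All odd moments of these measures vanish, since $\sigma(a+\frac12)=-\sigma(a)$.

Let $D(v,w)=G(v,w)-\zeta-\hat\mu(\{v,w\})$ for $v\ne w$, and let $D(v,v)=0$.
Computing the second moments of $\mu$ and comparing with \eqref{eq:K} gives, for $v\in V_s$,
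\[
D(v,w)=R(v,w)-\zeta+\mathbf 1_{\{w\in V_s\}}\,(\E_0-\E_s)(\Lambda_\delta-\Lambda)(\ip g{x_v-x_w}).
\]
The matrix $D$ is symmetric. By Lemma~\ref{lem:kernel}(i) and \eqref{eq:lip}, it is $O^*(\eta)$-Lipschitz in each variable.

Define the distance between two even subsets of $V$ as the least $\rho$-cost of a perfect matching of their symmetric difference.
This is a metric, because a union of two matchings splits into paths and cycles.
With $D(\emptyset)=0$, the function $D$ is $O^*(\eta)$-Lipschitz for this metric on the sets of size $0$ and $2$.
Indeed, $|D(v,w)-D(v',w')|$ is at most $O^*(\eta)$ times each of
\[
\rho(v,v')+\rho(w,w'),\qquad\rho(v,w')+\rho(w,v'),\qquad\rho(v,w)+\rho(v',w').
\]
By McShane's extension theorem, $D$ extends to all even sets with the same Lipschitz constant.
Let $D=0$ on odd sets. Define
\[
y=\tfrac12(\hat\mu+D)+\kappa\hat\pi+(\tfrac12-\kappa)\hat\iota,
\]
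where $\iota$ is uniform on the two constant sign vectors.
By \eqref{eq:Y}, $y$ has the required values on $\emptyset$ and on pairs.

\smallskip\noindent\textbf{Part 2.}
Fix $T$ with $|T|\le k$, and fix $f\in\{\pm1\}^T$.
Let $\sep(f)=\min\{\rho(v,w):f_v\ne f_w\}$, with $\sep(f)=1$ if $f$ is constant.
Take the least $j$ with $2^{-j}<\sep(f)$.
Then $f$ is constant on the trace of each cell of $\mathcal P_j$, so
\[
[\hat\pi]_f\ge2^{-j-1}2^{-k}\ge2^{-k-2}\sep(f).
\]
Since $2^k\le M$, it now suffices to prove
\begin{equation}\label{eq:SAgoal}
[\hat\mu+D]_f\ge-O^*(\eta)\sep(f).
\end{equation}

Suppose first that $\sep(f)=1$, and let $S\subseteq T$.
Moving one number $a_v$ by at most $3m\tau$ changes a moment by at most $12m\tau$, so $\hat\mu(S)-\hat\mu_0(S)=O^*(\tau)$.
Also $D(S)=O^*(\eta)$. As $[\hat\mu_0]_f\ge0$, we obtain \eqref{eq:SAgoal}.

\smallskip\noindent\textbf{Part 3.}
Suppose now that $\sep(f)=\rho(v,w)<1$, where $f_v\ne f_w$. Then $v$ and $w$ lie in one chart $V_s$.
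Write $\hat\mu+D=\hat\mu_s'+H$, where
\[
H=D+(\hat\mu_0-\hat\mu_s)+\sum_{s'\ne s}(\hat\mu_{s'}'-\hat\mu_{s'}).
\]
We have $[\hat\mu_s']_f\ge0$.
In the sum defining $[H]_f$, the sets $S$ and $S\triangle\{v,w\}$ appear with opposite signs.
So \eqref{eq:SAgoal} will follow from
\begin{equation}\label{eq:pairing}
H(S\triangle\{v,w\})-H(S)=O^*(\eta\rho(v,w))\qquad\text{for all even }S\subseteq T\text{ with }v\in S.
\end{equation}
The term $D$ satisfies this by construction.

For the other terms, observe that a product $\Gamma$ of an odd number of translates of $\sigma$ satisfies $\Gamma(t+\frac12)=-\Gamma(t)$.
Hence $\int_0^1\sigma(a+t)\Gamma(t)\,dt=2\int_{-a}^{1/2-a}\Gamma(t)\,dt$.
This is a Lipschitz function of $a$, with derivative $4\Gamma(-a)$ almost everywhere.
Each of the measures $\nu$ occurring in $H$ has $a_v=\ip g{x_v}$ and $a_w=\ip g{x_w}$.
Moving $a_v$ to $a_w$ turns the moment of $S$ into that of $S\triangle\{v,w\}$, whether or not $w\in S$.
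With $x(p)=(1-p)x_v+px_w$, we get
\[
\hat\nu(S\triangle\{v,w\})-\hat\nu(S)
=4\int_0^1\E\Big[\ip g{x_w-x_v}\prod_{u\in S\setminus\{v\}}\sigma\big(a_u-\ip g{x(p)}+\theta_{s(u)}-\theta_s\big)\Big]dp .
\]

For $\mu_0$ and $\mu_s$, and for fixed $p,\theta_1,\dots,\theta_m$, the bracket is one and the same mixture in $g$, of mass $\sqrt m|x_v-x_w|$.
By \eqref{eq:sampling}, the term $\hat\mu_0-\hat\mu_s$ contributes $O^*(\eta\rho(v,w))$.

For $\mu_{s'}'$ and $\mu_{s'}$ with $s'\ne s$, the brackets differ only in the numbers $a_u$ with $u\in V_{s'}$, each by at most $3m\tau$.
The variable $\theta_{s'}$ is independent of $i$ and $\theta_s$, and it has density at most $1/\delta$ on $[-\delta,\delta]$.
So the two products differ with probability $O^*(\tau)$.
The term $\hat\mu_{s'}'-\hat\mu_{s'}$ therefore contributes $O^*(\tau\rho(v,w))$. This proves \eqref{eq:pairing}.
\end{proof}

\section{Distance from the cut cone}

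\subsection{Dominated $\ell_1$ semimetrics have small average}\label{sec:cuts}

The argument of this subsection is that of \cite{OAI26}.
Let $x,y$ be independent and uniform on $[-1,1]^m$. We use the inequality
\begin{equation}\label{eq:poincare}
\E|h(x)-h(y)|\le C\,\E|\nabla h(x)|\qquad\text{for all $C^1$ functions }h,
\end{equation}
with $C$ independent of $m$.
For standard Gaussian $x,y$ it is the Maurey--Pisier inequality \cite{Pis86}.
It passes to the cube because the Gaussian distribution function is Lipschitz.

\begin{proposition}\label{prop:cuts}
We have $\E\,d(v_1(x),v_1(y))\ge c$.
If $d'=\sum_{A\subseteq V}\alpha_Ad_A$ with $\alpha_A\ge0$ and $d'\le d$, then $\E\,d'(v_1(x),v_1(y))\le C\lambda$.
\end{proposition}

\begin{proof}
We have $2\pi\dist(a,\Z)\ge1-\cos2\pi a$, and $|\sin a/a|\le e^{-ca^2}$ for $|a|\le2\pi$. For a unit vector $g$, this gives
\[
\E\cos(2\pi\ip g{x-y})=\prod_{j=1}^m\Big(\frac{\sin2\pi g^{(j)}}{2\pi g^{(j)}}\Big)^2\le e^{-c}.
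\]
The first claim now follows from Lemma~\ref{lem:distances}.

For the second claim, let $\omega(z)=\prod_jm\cos^2(\pi mz_j/2)$ on $[-1/m,1/m]^m$, and let $\omega=0$ elsewhere.
This is a log-concave $C^1$ probability density with $\int|\nabla\omega|\le2m^2$.
For $A\subseteq V$, put $f_s^A=\mathbf 1_A\circ v_s$, and put $h_s^A=f_s^A*\omega$ on $[-1,1]^m$.
By Lemma~\ref{lem:distances}, at every point of this cube,
\begin{equation}\label{eq:links}
\sum_A\alpha_A|f_1^A-h_1^A|\le\frac1m+5\delta\le\frac Cm,\qquad
\sum_A\alpha_A|\nabla h_1^A-\nabla h_s^A|\le10m^2\delta\le\frac Cm .
\end{equation}

The function $f_s^A$ is constant on the regions cut out by the hyperplanes $\ip{g_{s,i}}z\in\tau\Z$.
Let $q_s^A(x)$ be the integral of $\omega(x-z)$ over the facets across which $f_s^A$ jumps.
By the divergence theorem, $\nabla h_s^A(x)$ is a linear combination of the $g_{s,i}$ whose coefficients have total absolute value at most $q_s^A(x)$.
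Apply Lemma~\ref{lem:directions}(ii) to a unit vector $e$ with $\ip e{\nabla h_1^A(x)}=|\nabla h_1^A(x)|$.
At least half of the indices $s$ then satisfy $|\ip e{\nabla h_s^A(x)}|\le\lambda q_s^A(x)$. Averaging over them gives
\begin{equation}\label{eq:gradient}
|\nabla h_1^A(x)|\le\frac2m\sum_{s=1}^m\Big(\lambda\,q_s^A(x)+|\nabla h_1^A(x)-\nabla h_s^A(x)|\Big).
\end{equation}

Since the directions of a chart are nonparallel, the labels $v,w$ on the two sides of a facet have $\ell(v,w)=\tau/N$.
Thus $d'(v,w)\le2\tau/N$ by Lemma~\ref{lem:distances}.
Let $p_{s,i}$ be the density of $\ip{g_{s,i}}{x+z}$, where $z$ is independent of $x$ and has density $\omega$.
It is log-concave, hence unimodal.
It is at most $\sqrt m$, because some coordinate of $g_{s,i}$ has absolute value at least $1/\sqrt m$.
So $\sum_{j\in\Z}p_{s,i}(j\tau)\le1/\tau+\sqrt m\le2/\tau$, and
\[
\sum_A\alpha_A\,\E q_s^A(x)\le\frac{2\tau}N\sum_{i=1}^N\sum_{j\in\Z}p_{s,i}(j\tau)\le4 .
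\]
With \eqref{eq:links} and \eqref{eq:gradient}, this gives $\sum_A\alpha_A\E|\nabla h_1^A(x)|\le8\lambda+C/m$.
Finally, by \eqref{eq:poincare} and \eqref{eq:links},
\[
\E\,d'(v_1(x),v_1(y))=\sum_A\alpha_A\,\E|f_1^A(x)-f_1^A(y)|\le C\Big(\lambda+\frac1m\Big).
\]
Since $\lambda\ge1/m$, the proof is complete.
\end{proof}

\subsection{Proofs of the main results}\label{sec:final}

From here on, constants may depend on the fixed integer $L$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $q=k+\log\log n$. We choose a small constant $c_1\le1$ and then a large constant $C_1$.
If $\sqrt{\log n}\le C_1q$, take $d(i,j)=1/2$ for $i\ne j$.
This is an average of cuts, and it has the required properties.

Otherwise let $m=\lfloor c_1(\log n)/q\rfloor$.
Then $\log M\le q$, and $m\ge m_0(L)$ when $C_1$ is large.
By \eqref{eq:size}, $|V|\le\sqrt n$ when $c_1$ is small. Moreover,
\[
\lambda=8\sqrt{9L(\log M)/m}\le Cq/\sqrt{\log n}.
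\]
Let $\nu$ be the law of $v_1(x)$.
Choose a map $\phi:[n]\to V$ under which each $v\in V$ has at least $\lfloor(n-|V|)\nu(v)\rfloor+1$ preimages.
It is onto, and the image of the uniform measure on $[n]$ is within $n^{-1/2}$ of $\nu$ in total variation.
Put $\tilde d(i,j)=d(\phi(i),\phi(j))$.

Summing a vector $b\in\R^n$ over the fibers of $\phi$ cannot decrease $\gamma(b)$.
So $\tilde d\in\GAP_n$ by Proposition~\ref{prop:gap}.
Copying signs along the fibers shows that $\tilde d\in\SA_{n,k}$, by Proposition~\ref{prop:SA}.
Any $d'\in\CUT_n$ with $d'\le\tilde d$ vanishes on the fibers, so it comes from an $\ell_1$ semimetric on $V$ that is dominated by $d$.
All these distances are at most $1$. Proposition~\ref{prop:cuts} therefore gives
\[
\avg(\tilde d)\ge c-2n^{-1/2},\qquad\avg(d')\le C\lambda+2n^{-1/2}.
\]
Since $\log n>C_1^2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
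Hypermetrics are of negative type, so both upper bounds follow from Proposition~\ref{prop:upper}.
Let $d$ be given by Theorem~\ref{thm:main}.

For (i), take $k=2$ and identify points at distance zero. The result is a hypermetric space.
An embedding into $\ell_1$ with distortion $D$ gives $d'\in\CUT_n$ with $d/D\le d'\le d$.
Hence $D\ge\avg(d)/\avg(d')$.

For (ii), consider the linear program
\[
\max\Big\{\sum_A\alpha_A\avg(d_A)\ :\ \alpha\ge0,\ \sum_A\alpha_Ad_A\le d\Big\}.
\]
Its value is at most $C(k+\log\log n)/\sqrt{\log n}$.
An optimal dual solution consists of capacities $c_{ij}\ge0$ such that $\sum_{i<j}c_{ij}d(i,j)$ equals this value, and $\sum_{i<j}c_{ij}d_A(i,j)\ge\avg(d_A)$ for every $A$.
Since $\avg(d)\ge c$, these capacities have the asserted gap.
\end{proof}

\section{Conclusions}

We have shown that the worst $\ell_1$ distortion of an $n$-point hypermetric space is $(\log n)^{1/2-o(1)}$.
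The same exponent governs the semidefinite relaxation of uniform Sparsest Cut with all gap inequalities and $(\log n)^{o(1)}$ Sherali--Adams rounds.
Thus no rounding of the constant term of an eigenvector inequality can improve the worst-case guarantee of \cite{ARV09} by more than a factor $O(\log\log n)$.

Our results have three limitations.
A factor $\log\log n$ still separates the upper and lower bounds.
The Sherali--Adams bound is unbounded only for $k=o(\sqrt{\log n})$.
Finally, the proof does not cover the Lasserre hierarchy, or those inequalities of \cite{DJKLM26} in which the nonconstant coefficients are rounded as well.

\end{document}
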